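\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{The effective potential and the spectral radii of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral radius $\lambda$ of a finite graph is an algebraic integer whose conjugates all lie in $[-\lambda,\lambda]$. We prove the converse for every $\lambda\geq 3/\sqrt2\approx 2.12$. It is classical for $\lambda\le 2$ and false for some $\lambda$ just above $2$. The proof builds a graph together with a positive vector whose effective potential vanishes identically. The graph consists of wells separated by long barriers, and the decoupling of distant wells lets us tune each well independently at all the conjugates of $\lambda$. As consequences, we obtain an arithmetic criterion and a power saving error term in the problem of equiangular lines with a fixed angle, and we show that every Salem number larger than $2$ is a pseudo-Anosov stretch factor.
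\end{abstract}

\maketitle

\section{Introduction: history and motivation}

The adjacency matrix $A_G$ of a finite simple graph $G$ is integral, symmetric and non-negative. These properties force its largest eigenvalue, the \emph{spectral radius} $\lambda=\rho(G)$, to obey two arithmetic conditions:
\begin{itemize}
\item[(i)] (Total reality) $\lambda$ is an algebraic integer and all its conjugates are real.
\item[(ii)] (Dominance) Every conjugate $\lambda'$ of $\lambda$ satisfies $|\lambda'|\leq\lambda$.
\end{itemize}
This paper is about the inverse problem of deciding which numbers are spectral radii of graphs.

Two neighboring problems have complete answers. Hoffman conjectured that every number satisfying (i) is \emph{some} eigenvalue of a graph. This was proved by Estes~\cite{Estes} (see also Ref.~\cite{BEG}), and Salez~\cite{Salez} showed that the graph can be taken to be a tree. In the other direction, if one gives up symmetry, Lind~\cite{Lind} proved that every positive algebraic integer satisfying (ii) is the spectral radius of a non-negative integer matrix. Neither result says when a number is the \emph{largest} eigenvalue of an \emph{undirected} graph. One source of difficulty is that a graph with spectral radius $\lambda$ has vertex degrees at most $\lambda^2$, however large the algebraic degree of $\lambda$ may be.

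The problem has come up in at least two other subjects. Jiang and Polyanskii~\cite{JP} drew attention to it in connection with equiangular lines. By the theorem of Jiang, Tidor, Yao, Zhang and Zhao~\cite{JTYZZ}, the asymptotic number of lines with a given common angle depends on whether a certain number is a spectral radius. In surface topology, Thurston's construction~\cite{Thurston} turns spectral radii of bipartite graphs into stretch factors of pseudo-Anosov maps. The closest earlier results that we know come from this side. Pankau~\cite{Pankau} and Liechti and Pankau~\cite{LP} show, in effect, that if $\mu+\mu^{-1}>2$ satisfies (i) and (ii), then $\mu^k+\mu^{-k}$ is a spectral radius for \emph{some} positive integer $k$.

\begin{example}[Small spectral radii]\label{small}
If $0<\lambda\leq2$ satisfies (i) and (ii), then Kronecker's theorem gives $\lambda=2\cos(\pi/n)$ or $\lambda=2$, and $\lambda$ is the spectral radius of a path or a cycle. Just above $2$ the two conditions are not sufficient. Indeed, no graph has spectral radius in $(2,2.006)$, by the classification of the graphs with $\rho\le\sqrt{2+\sqrt5}$ in Refs~\cite{CDG,BN}. On the other hand, the interval $[-1.999,2.005]$ contains infinitely many full sets of conjugate algebraic integers~\cite{Robinson}, and only finitely many of them lie in $[-1.999,2]$. Shearer~\cite{Shearer} proved that spectral radii are dense in $[\sqrt{2+\sqrt5},\infty)$. Up to $3/\sqrt2$, however, the graphs remain very special. Woo and Neumaier~\cite{WN} showed that each connected graph with $2<\rho\le 3/\sqrt2$ is a path or a cycle with some paths attached to it.
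\end{example}

We shall prove that from $3/\sqrt2$ on, where this structure theory ends, conditions (i) and (ii) are the only restrictions.

Our terminology comes from the work of Filoche, Mayboroda and Tao~\cite{FMT} on symmetric $Z$-matrices, that is, matrices with non-positive off-diagonal entries. They attach to such a matrix $M$ and a positive vector $u$ the \emph{effective potential} $(Mu)_i/u_i$. They show that eigenvectors decay across the barriers of this potential, so that well separated wells decouple. Our construction resembles this picture in reverse: we choose $u$ first and then build a graph on which the effective potential of $\lambda I-A_G$ is zero. Decoupling is what makes the arithmetic manageable. A well behind a long barrier can resonate at one conjugate of $\lambda$ while being almost invisible at the larger ones. Our barriers are paths, so we can compute the decay exactly in place of quoting the general estimates of Ref.~\cite{FMT}.

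\section{Main results}

We use the terminology of Ref.~\cite{FMT} in the following special case.

\begin{definition}[Effective potential]
Let $G$ be a finite graph and let $\lambda>0$. A \emph{landscape} on $G$ is a positive function $u$ on its vertices. Its \emph{effective potential} is
\begin{equation}\label{pot}
\overline v_i:=\frac{((\lambda I-A_G)u)_i}{u_i}=\lambda-\frac1{u_i}\sum_{j\sim i}u_j .
\end{equation}
\end{definition}

If $\overline v\equiv0$, then $\rho(G)=\lambda$. Our main result says that this can be achieved whenever the arithmetic allows it.

\begin{theorem}[Spectral radii of graphs]\label{main}
For a real number $\lambda\geq3/\sqrt2$ the following are equivalent:
\begin{itemize}
\item[(a)] $\lambda$ is the spectral radius of a finite simple graph;
\item[(b)] $\lambda$ is the spectral radius of a finite connected simple bipartite graph;
\item[(c)] $\lambda$ is an algebraic integer and all its conjugates lie in $[-\lambda,\lambda]$.
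\end{itemize}
\end{theorem}

Together with Example~\ref{small}, this determines all spectral radii outside the window $2<\lambda<3/\sqrt2$. We do not obtain an arithmetic description inside the window, and we do not know whether $3/\sqrt2$ is the least constant for which the theorem holds.

Only the implication from (c) to (b) needs proof. Let $\lambda\ge 3/\sqrt2$ satisfy (c), and put
\[
\beta:=\lambda^2,\qquad K:=\QQ(\beta)\subset\RR .
\]
Since $9/2$ is not an algebraic integer, $\beta>9/2$. Let $\cO$ be the ring of integers of $K$. By (c), the conjugates of $\beta$ can be listed as
\[
\beta=\beta_1>\beta_2>\dots>\beta_D>0 .
\]
They define the real places $1,\dots,D$ of $K$ and an embedding $K\subset\RR^D$, under which $\cO$ is a lattice. Products and quotients in $\RR^D$ are taken coordinatewise. Inequalities between elements of $K$ always refer to the first place.

\begin{definition}[Depths]\label{depth}
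Let $f(z):=\beta/(\beta-z)$. The set of \emph{depths} is the smallest set $\cR\subset K$ which contains $0$ and obeys the rule
\begin{equation}\label{rule}
r_1,\dots,r_k\in\cR,\quad r_1+\dots+r_k<\beta\quad\Longrightarrow\quad f(r_1+\dots+r_k)\in\cR .
\end{equation}
\end{definition}

We will see that for each $r\in\cR$ there is a tree which, when attached to a vertex, lowers the effective potential there by $r/\lambda$. We call such a vertex a \emph{well} of depth $r$. Let $a$ be the smaller fixed point of $f$.

\begin{theorem}[Independent tuning of a well]\label{tuning}
Let $S$ consist of the $D$ real places of $K$ and any finite set of finite places. Then the closure of $\cR$ in the product of completions $\prod_{v\in S}K_v$ contains
\[
[a,\infty)\times\prod_{v\in S\setminus\{1\}}K_v .
\]
\end{theorem}

In other words, one can prescribe approximately the depth of a well, all its conjugates, and its behavior at finitely many primes, with no constraint linking them. Theorem~\ref{main} requires exact equalities. To get them we use a fixed finite stock of wells, and we let the values of the landscape range over a fine lattice in $\RR^D$. Every loose end of a partial construction can then be continued so as to leave, on average, at most half of a loose end. A linear system turns this into a finite graph with no loose ends.

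Two applications seem worth recording. Their proofs are in Section~\ref{conseq}.

\medskip
{\bf Equiangular lines.} For $0<\alpha<1$, let $N_\alpha(d)$ be the largest number of lines through the origin of $\RR^d$ with pairwise angle $\arccos\alpha$. Put $\lambda_\alpha:=(1-\alpha)/(2\alpha)$. If $\lambda_\alpha$ is the spectral radius of a graph, and $k$ is the least order of such a graph, then $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$ for large $d$. Otherwise $d\le N_\alpha(d)\le d+O_\alpha(d/\log\log d)$. Both statements are from Ref.~\cite{JTYZZ}, which leaves open the growth of $N_\alpha(d)-d$ in the second case. Schildkraut~\cite{Schildkraut} showed that this difference can be unbounded.

\begin{corollary}\label{lines}
If $\alpha\leq1/(1+3\sqrt2)$, then $\lim_{d\to\infty}N_\alpha(d)/d>1$ if and only if $\lambda_\alpha$ is an algebraic integer with all its conjugates in $[-\lambda_\alpha,\lambda_\alpha]$. Moreover, for every $\alpha\in(0,1)$ for which the limit equals $1$, there is $c=c(\alpha)>0$ such that
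\[
N_\alpha(d)=d+O_\alpha(d^{1-c}).
\]
\end{corollary}

{\bf Stretch factors.} A \emph{Salem number} is an algebraic integer $\mu>1$ of degree at least $4$ whose other conjugates are $\mu^{-1}$ and numbers of modulus one. Pankau~\cite{Pankau} proved that every Salem number has a power which is a pseudo-Anosov stretch factor. Above $2$ no power is needed.

\begin{corollary}\label{salem}
Every Salem number $\mu>2$ is the stretch factor of a pseudo-Anosov mapping class on a closed orientable surface. The mapping class can be taken to be a product of two multitwists.
\end{corollary}

\section{Wells and barriers}\label{wells}

In this section we reduce Theorem~\ref{main} to a problem about multigraphs with degrees $2$ and $3$. For a real symmetric matrix $M=(m_{ij})$ and a positive vector $u$, expanding the square gives
\begin{equation}\label{gs}
\langle M\varphi,\varphi\rangle=\sum_i\frac{(Mu)_i}{u_i}\,\varphi_i^2-\frac12\sum_{i\neq j}m_{ij}u_iu_j\Big(\frac{\varphi_i}{u_i}-\frac{\varphi_j}{u_j}\Big)^2 .
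\end{equation}
This is the classical ground state representation, which appears in Ref.~\cite{FMT} as a double commutator identity. It shows that a symmetric $Z$-matrix is bounded below by its effective potential. In particular, if \eqref{pot} vanishes identically, then $\lambda I-A_G$ is positive semidefinite and annihilates $u$. Every component of $G$ then has spectral radius $\lambda$.

\begin{lemma}[Wells]\label{well}
For every non-zero $r\in\cR$ there are a finite tree $T$ with root $o$ and a positive function $h$ on $T$ such that $(\lambda I-A_T)h=\delta_o$ and $h(o)=r/\lambda$.
\end{lemma}

\begin{proof}
We argue by induction on the rule \eqref{rule}, discarding the $r_i$ which are zero. Let $(T_i,h_i)$ correspond to $r_i$; there may be none. Join their roots to a new root $o$. Put $h(o):=\lambda/(\beta-\sum r_i)>0$ and $h:=h(o)h_i$ on $T_i$. Then $(\lambda I-A_T)h$ vanishes on each $T_i$, and at $o$ it equals $h(o)(\lambda-\sum r_i/\lambda)=1$.
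\end{proof}

Suppose that we join $o$ to a vertex $i$ of a graph with a landscape $u$, and extend $u$ to $T$ by $u_ih$. The effective potential is then zero on $T$, it drops by $r/\lambda$ at $i$, and it is unchanged elsewhere. The depth $0$ corresponds to attaching nothing.

Moving a tree one edge further away replaces $r$ by $f(r)$. To follow this at all real places, write $f_t(z):=t/(t-z)$. For $t>4$ this map has two fixed points $a_t<b_t$, with $a_t+b_t=a_tb_t=t$, and a direct computation gives
\begin{equation}\label{decay}
\frac{f_t^{\,n}(z)-a_t}{b_t-f_t^{\,n}(z)}=\Big(\frac{a_t}{b_t}\Big)^n\,\frac{z-a_t}{b_t-z}.
\end{equation}
This is the exponential decoupling that we need. The influence of whatever lies behind a long path tends to zero, except near the resonant value $z=b_t$. We will also use that $a_t$ decreases with $t$, that $b_t$ increases with $t$, and that
\begin{equation}\label{mono}
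0<f_{t'}(z')\leq f_t(z)\qquad\text{whenever } 0\leq z'\leq z<t\leq t' .
\end{equation}
Write $a=a_\beta$ and $b=b_\beta$. Since $a_{9/2}=3/2$ and $b_{9/2}=3$, we have
\begin{equation}\label{thr}
a<3/2,\qquad 2a<3<b<\beta,\qquad 3a<\beta .
\end{equation}
The last inequality says that a junction of three long paths is still a barrier. This is the origin of the constant $3/\sqrt2$.

Define $U_{-1}:=0$, $U_0:=1$ and $U_{n+1}:=\lambda U_n-U_{n-1}$. These numbers increase to infinity, and $\lambda U_{n-1}/U_n=f^n(0)$ by induction. For even $L\ge2$ the numbers $p:=U_{L-1}/\lambda$ and $q:=U_{L-2}$ lie in $\ZZ[\beta]$. As $L\to\infty$ we have $p\to\infty$ and $q/p\to a$. By \eqref{thr} we can therefore fix an even $L$ such that
\begin{equation}\label{kappa}
\kappa:=p\beta-3q>3\qquad\text{and}\qquad p(\beta-a)-2q>4 .
\end{equation}
Note that $\kappa\in\cO$. We set
\begin{equation}\label{Theta}
\Theta:=\{p(\beta-r)-2q:\ r\in\cR\}\subset K .
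\end{equation}

\begin{lemma}[Barriers]\label{reduce}
Let $\Gamma$ be a non-empty finite loopless multigraph with all degrees equal to $2$ or $3$, and let $u$ be a positive function on its vertices. Assume that $(A_\Gamma u)_i/u_i$ equals $\kappa$ at each vertex of degree $3$ and belongs to $\Theta$ at each vertex of degree $2$. Then $\lambda$ is the spectral radius of a connected simple bipartite graph.
\end{lemma}

\begin{proof}
Replace each edge $ij$ by a path with $L$ edges, and give its $k$-th vertex the value
\[
\frac{U_{L-1-k}\,u_i+U_{k-1}\,u_j}{U_{L-1}}>0,\qquad 0\leq k\leq L .
\]
The effective potential vanishes inside these paths. If a vertex $i$ of $\Gamma$ of degree $d$ is made into a well of depth $r$, its effective potential becomes
\[
\lambda-\frac r\lambda-\frac1{\lambda p}\Big(dq+\frac{(A_\Gamma u)_i}{u_i}\Big)
=\frac1{\lambda p}\Big(p(\beta-r)-dq-\frac{(A_\Gamma u)_i}{u_i}\Big).
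\]
This is zero for $r=0$ if $d=3$, and for a suitable $r\in\cR$ if $d=2$. The resulting graph is simple and bipartite because $L$ is even. By \eqref{gs}, any of its components will do.
\end{proof}

\section{The proof of the main results}

We first prove Theorem~\ref{tuning}, starting from two lemmas. The first is a simpler relative of the argument by which Salez~\cite{Salez} generates a number field from trees. It is simpler because $f^{-1}$ is allowed, and its last step is a case of Hua's identity.

\begin{lemma}\label{hua}
Let $Y\subset K\cup\{\infty\}$ contain $0$ and be invariant under $f$ and $f^{-1}$. If $Y\cap K$ is closed under addition, then $K\subset Y$.
\end{lemma}

\begin{proof}
The set $Y$ contains $1=f(0)$ and $\beta=f^{-2}(0)$. With any $y\in K\setminus\{0\}$ it contains $f(y+\beta)=-\beta/y$, so it also contains $-\beta$ and $-1$. Hence $Y_0:=\{y\in K:\pm y\in Y\}$ is an additive group containing $1$ and $\beta$, and $Y_0\setminus\{0\}$ is invariant under $y\mapsto y^*:=\beta/y$. Since $y/n=(ny^*)^*$, it is a vector space over $\QQ$. For $y\neq0,1$ we have
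\[
\big(1+(y^*-\beta)^*\big)^*=\beta-\beta y .
\]
Thus $\beta Y_0\subset Y_0$, and so $Y_0=\QQ[\beta]=K$.
\end{proof}

The second lemma is a form of Shearer's construction with caterpillars~\cite{Shearer}. We include a proof because we need a different statement from his.

\begin{lemma}\label{cater}
Let $t>2+\sqrt5$. The numbers obtained from $a_t$ by finitely many steps $z\mapsto f_t(z+k)$, where $k\geq0$ is an integer and $z+k<t$, are dense in $[a_t,\infty)$.
\end{lemma}

\begin{proof}
In this proof we drop the index $t$ from $f_t,a_t,b_t$. The hypothesis is equivalent to $b>a+1$, and also to $a^2<a+1$. Let $F$ be the closure of the set in question, and suppose that a non-empty open interval $J\subset(a,\infty)$ misses $F$.

The interval $f^{-1}(J)\subset(a,t)$ misses $F+k$ for every integer $k\geq0$. In particular it contains none of the points $a+k$. So for some $k\ge0$ the interval $J_1:=f^{-1}(J)-k$ lies in $(a,a+1)$, and it misses $F$. Repeating this, we get intervals $J_{n+1}=f^{-1}(J_n)-k_n$ in $(a,a+1)$ which miss $F$. Infinitely many $k_n$ are positive, because $f^{-n}(z)\to b$ for $z\in(a,b)$.

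Measure lengths in $(a,b)$ by $dz/\phi(z)$, where $\phi(z):=(z-a)(b-z)$. By \eqref{decay}, $f$ preserves these lengths. If $z\in f^{-1}(J_n)$, then $z<f^{-1}(a+1)=ta/(a+1)$. So for $k=k_n\geq1$,
\[
\phi(z)-\phi(z-k)=k(t-2z+k)\geq t+1-\frac{2ta}{a+1}=\frac{a+1-a^2}{a+1}>0,
\]
where we used $t(a-1)=a^2$. As $\phi$ is bounded on $(a,b)$, each such step multiplies the length by at least a fixed factor larger than $1$. The lengths of the $J_n$ are therefore unbounded. However, the points $f^n(a+1)$ with $n\geq1$ lie in $F$, and they cut $(a,a+1)$ into intervals of equal finite length. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tuning}]
Let $X$ be the closure of $\cR$ in the compact space $\prod_{v\in S}\PP^1(K_v)$. M\"obius maps with coefficients in $K$ act on this space coordinatewise, and $f$ acts at the real place $j$ as $f_{\beta_j}$. Call a point \emph{finite} if none of its coordinates is $\infty$. By continuity, \eqref{rule} extends to $X$ as follows. If $z$ is a sum of points of $X$, all but at most one of them finite, and the first coordinate of $z$ is a real number less than $\beta$, then $f(z)\in X$. Since $1\in\cR$, the summands may include any non-negative integer.

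None of the $\beta_j$ equals $4$, $3+\sqrt2$ or $9/2$, because these numbers have no conjugate larger than $9/2$. Let $P_0$ consist of the finite places in $S$ and the real places with $\beta_j<4$. At the other places write $a_j,b_j$ for $a_{\beta_j},b_{\beta_j}$, and put $\mathbf a:=(a_j)_{j\notin P_0}$.

For $P\subset S$, let $[z]_P$ be the set of all points which agree with $z$ outside $P$. A M\"obius map $\Phi$ sends $[z]_P$ onto $[\Phi(z)]_P$, and the condition $[z]_P\subset X$ is closed in $z$. We say that a set $P$ with $P_0\subset P\subset S\setminus\{1\}$ is \emph{free} if $[\mathbf a]_P\subset X$. We will show in three steps that $S\setminus\{1\}$ is free. Applying the maps of Lemma~\ref{cater} with $t=\beta$ to $[\mathbf a]_{S\setminus\{1\}}$ then proves the theorem.

\smallskip
\emph{Step 1: $P_0$ is free.} The map $f^2$ is given by the matrix
\begin{equation}\label{f2}
\begin{pmatrix}-1&\beta\\-1&\beta-1\end{pmatrix}\in \mathrm{SL}_2(\cO),
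\end{equation}
whose trace is $\beta-2$. At every place of $P_0$ this matrix lies in a compact group. Hence there are $n_k\to\infty$ such that $f^{n_k}$ tends to the identity at all places of $P_0$. At any other place, $f^{n_k}(z)\to a_j$ for $z\neq b_j$, by \eqref{decay}.

Consider the closed set $Y$ of all $y\in\prod_{v\in P_0}\PP^1(K_v)$ with $(\mathbf a,y)\in X$. It contains $0$, since $f^{n_k}(0)\to(\mathbf a,0)$. It is invariant under $f$, and hence under $f^{-1}=\lim f^{n_k-1}$. Let $y,y'\in Y$ be finite. At the first place $2a<b$, and $f$ preserves $[0,b)$. Therefore $f^n(2\mathbf a,y+y')\in X$ for all $n\geq1$. We also have $2a_j\neq b_j$, because $\beta_j\neq9/2$. Passing to the limit along $n_k$ gives $y+y'\in Y$.

By Lemma~\ref{hua}, $Y$ contains the image of $K$. This image is dense by the weak approximation theorem, so $P_0$ is free.

\smallskip
\emph{Step 2: the conjugates just above $4$.} Let $P_1$ be the set of real places with $4<\beta_j<3+\sqrt2$. We claim that $P_0\cup P_1$ is free, and we may assume that $P_1$ is not empty. Put
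\[
g(z):=f^5(z+1),\qquad w:=f\circ g .
\]
By \eqref{f2}, at a real place with $\beta_j=t$ the map $w$ is given by a matrix of determinant one and trace
\[
2+(t-1)(t^2-6t+7).
\]
This function increases on $[4,\infty)$. It equals $-1$ at $t=4$ and $2$ at $t=3+\sqrt2$. So $w$ is elliptic at the places of $P_1$ and hyperbolic at the places outside $P_0\cup P_1$. Choose $m_k\to\infty$ such that $w^{m_k}$ tends to the identity at all places of $P_1$.

The successive images of $11/4$ under $f_{9/2}$ are
\[
\tfrac{18}7,\quad\tfrac73,\quad\tfrac{27}{13},\quad\tfrac{13}7,\quad\tfrac{63}{37}<\tfrac74 .
\]
By \eqref{mono}, at the first place each of $f,g,w$ maps $[0,7/4]$ into itself, using only steps allowed by \eqref{rule}. By \eqref{decay} and \eqref{thr} we can fix $n\ge1$ with $2f^n(7/4)<b$ and $f^n(2f^n(7/4))\leq7/4$. The set $\cR':=\cR\cap[0,7/4]$ is then stable under $f$, $g$, $w$ and the operation
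\[
(r,r')\mapsto f^n\big(f^n(r)+f^n(r')\big).
\]
Let $Y'$ be the closure of $\cR'$ in $\prod_{j\in P_1}\PP^1(\RR)$. It is invariant under $f$, $g$ and $w^{-1}=\lim w^{m_k-1}$, and hence under $f^{-1}=g\circ w^{-1}$. If $y,y'\in Y'$ are finite, we approximate $f^{-n}(y)$ and $f^{-n}(y')$ by elements of $\cR'$. This gives $f^n(y+y')\in Y'$, so $y+y'\in Y'$. As in Step 1, it follows that $Y'$ is the whole product.

For $r\in\cR'$ put $z(r):=f^n(\mathbf a+f^n(r))$, a point with coordinates at the places outside $P_0$. Its first coordinate lies in $[0,7/4]$, since $a\le f^n(7/4)$. By Step 1,
\[
[w^m(z(r))]_{P_0}\subset X\qquad\text{for all }m\geq0 .
\]
Each coordinate of $z(r)$ is an injective function of $r$. So, after discarding finitely many $r$, we may assume that at no place outside $P_0\cup P_1$ is $z(r)$ the repelling fixed point of $w$. At these places $w^{m_k}(z(r))$ converges to the attracting fixed point $a'_j$, which does not depend on $r$. At the places of $P_1$ it converges to $z(r)$, and these limits are still dense in $\prod_{j\in P_1}\PP^1(\RR)$. Hence $[\mathbf a']_{P_0\cup P_1}\subset X$, where $\mathbf a':=(a'_j)$.

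Finally, $a'_1\in[0,7/4]$, and $a'_j\neq b_j$ because $w(b_j)=f^6(b_j+1)\neq b_j$. Applying $f^m$ and letting $m\to\infty$, we conclude that $P_0\cup P_1$ is free.

\smallskip
\emph{Step 3: resonant wells.} We add the remaining places one at a time, in increasing order of $\beta_j$. Let $j\geq2$ satisfy $\beta_j>3+\sqrt2$, and assume that $P:=S\setminus\{1,\dots,j\}$ is free. Fix $y\in\PP^1(\RR)\setminus\{a_j\}$. At the place $j$ we have $f^{-n}(y)\to b_j$.

Since $3+\sqrt2>2+\sqrt5$, Lemma~\ref{cater} applies with $t=\beta_j$. For large $n$ it provides a composition $\Phi_n$ of maps $z\mapsto f(z+k)$ such that $\Phi_n(a_j)$ is as close to $f^{-n}(y)$ as we wish. We can thus arrange that, at the place $j$,
\[
\Phi_n(a_j)\to b_j\qquad\text{and}\qquad f^n(\Phi_n(a_j))\to y .
\]
Now let $i<j$, so that $\beta_i>\beta_j$ and $a_i<a_j$. By \eqref{mono}, all the steps in $\Phi_n$ are allowed at the place $i$, and there
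\[
0\leq\Phi_n(a_i)\leq b_j+o(1).
\]
Since $b_j<b_i$, formula \eqref{decay} gives $f^n(\Phi_n(a_i))\to a_i$. The case $i=1$ of these remarks also shows that $[f^n(\Phi_n(\mathbf a))]_P\subset X$ for large $n$. In the limit, $X$ contains every point with coordinates $a_1,\dots,a_{j-1},y$ at the places $1,\dots,j$. As $X$ is closed, $P\cup\{j\}$ is free.
\end{proof}

In view of \eqref{kappa} and \eqref{Theta}, we have proved the following.

\begin{corollary}\label{dense}
For every integer $N\geq1$, the closure in $\RR^D$ of the set of those $\theta\in\Theta$ which are integral at all primes dividing $N$ contains $(0,4]\times\RR^{D-1}$.
\end{corollary}

We turn to the construction of the multigraph in Lemma~\ref{reduce}. Labelling vertices by lattice points goes back to Lind~\cite{Lind}. Assembling a finite graph from local pieces by solving linear equations is familiar from Leighton's theorem on common covers~\cite{Leighton}.

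Let $B$ be the complete binary tree of height three, with one extra leaf attached to its root $o$. The extra leaf is the \emph{entrance}, and the other eight leaves are the \emph{exits}. The seven \emph{inner} vertices have degree $3$. In each pair of sibling exits, we give one the color $1$ and the other the color $2$.

A \emph{labelling} is a map $u:B\to\RR^D$ such that
\begin{equation}\label{label}
\sum_{j\sim i}u(j)=\kappa\,u(i)\qquad\text{at every inner vertex }i .
\end{equation}
Labellings can be parametrized linearly in two ways. First, we may prescribe $u$ at the entrance, at $o$, and at one child of each inner vertex, and solve \eqref{label} from the root down. Second, we may prescribe $u$ at the nine leaves. To see this, let $A'$ be the adjacency matrix of the inner vertices. For the constant landscape, the effective potential of $\kappa I-A'$ is at least $\kappa-3>0$. By \eqref{gs}, the determinant of this matrix is a non-zero element of $K$, so it is non-zero at every place.

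Let $Q:=[1,2]^D$, and let $Z$ be the set of all values taken at inner vertices by labellings whose leaf values lie in $Q$. At the first place the matrix $(\kappa I-A')^{-1}$ has positive entries, and by \eqref{label} the largest value of such a labelling is attained at a leaf. Hence $Z$ is a compact subset of $(0,2]\times\RR^{D-1}$. It has non-empty interior, since the entries of $(\kappa I-A')^{-1}$ are non-zero at every place. The set
\[
\cC:=\{(z+z')/x:\ z,z'\in Z,\ x\in Q\}
\]
is then a compact subset of $(0,4]\times\RR^{D-1}$.

Let $\eta>0$ be small. By Corollary~\ref{dense} there is a finite set $\Theta_1\subset\Theta$ which comes within $\eta$ of every point of $\cC$. Choose a positive integer $N_1$ with $N_1\Theta_1\subset\cO$. Applying the corollary with $N=N_1$, we find a second such set $\Theta_2$ and a positive integer $N_2$ with
\[
N_2\Theta_2\subset\cO,\qquad\gcd(N_1,N_2)=1 .
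\]
Finally, let $H$ be a large integer and put $\Lambda:=H^{-1}\cO$.

\begin{definition}[Blocks and types]
A \emph{block} is a copy of $B$ with a $\Lambda$-valued labelling and a choice of color for the entrance, such that every leaf of color $c$ has its value in $Q\cap N_c\Lambda$. A \emph{type} is a triple $(c,x,z)$ with
\[
c\in\{1,2\},\qquad x\in Q\cap N_c\Lambda,\qquad z\in Z\cap\Lambda .
\]
The type of a leaf of a block consists of its color, its value, and the value of its neighbor. Two types \emph{fit} if they have the form $(c,x,z)$ and $(c,x,z')$ with $(z+z')/x\in\Theta_c$.
\end{definition}

The set of types is finite, and it is non-empty when $H$ is large. Identifying two leaves whose types fit produces a vertex of degree $2$ of the kind required in Lemma~\ref{reduce}.

\begin{lemma}[Loose ends]\label{loose}
If $\eta$ is small enough, and $H$ is then large enough, the following holds for every type $s$. There is a collection of $n_s\geq1$ blocks whose entrances all fit $s$, and whose exits can be arranged in disjoint fitting pairs with at most $n_s/2$ exits left over.
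\end{lemma}

\begin{proof}
Constants $C$ below are independent of $s$, $\eta$, $N_1$, $N_2$ and $H$. The terms $o(1)$ tend to zero as $H\to\infty$ with $\eta,N_1,N_2$ fixed, uniformly in all other variables.

Let $s=(c,x,z)$. Let $u^*$ be the labelling equal to $x$ at the entrance and to $(\frac32,\dots,\frac32)$ at every exit. Choose $\theta\in\Theta_c$ within $\eta$ of $(z+u^*(o))/x\in\cC$, and put $\hat z:=\theta x-z$. Then $\hat z\in\Lambda$ and $|\hat z-u^*(o)|\leq C\eta$. By the first parametrization, there is a labelling $\bar u$ with $|\bar u-u^*|\leq C\eta$ which equals $x$ at the entrance and $\hat z$ at $o$.

Let $E$ be the space of labellings which vanish at the entrance and at $o$. It has dimension $7D$, and we give it the Euclidean norm of $(\RR^D)^B$. Let $\cB$ be the closed ball of radius $1/4$ about $\bar u$ in $\bar u+E$. For small $\eta$, every labelling in $\cB$ has all its leaf values in $Q$.

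Let $\cL$ be the set of $\Lambda$-valued labellings in $\bar u+E$ whose value at each exit of color $c'$ lies in $N_{c'}\Lambda$. Our collection consists of two copies of each element of $\cL\cap\cB$, with the entrance colored $c$. These are blocks, and their entrances have the type $(c,x,\hat z)$, which fits $s$.

Fix an exit $\ell$, with color $c'$, parent $\ell'$ and grandparent $\ell''$. Put $\pi(u):=(u(\ell),u(\ell'))$. We claim that
\begin{equation}\label{onto}
\pi(\cL)=N_{c'}\Lambda\times\Lambda .
\end{equation}
Given $(x',z')$ in the right-hand side, put $x'$ at $\ell$, zero at the sibling of $\ell$, $z'$ at $\ell'$, and $\kappa z'-x'$ at $\ell''$. Then \eqref{label} holds at $\ell'$. Since $\ell''$ is a child of $o$ and $\kappa\in\cO$, we can fill in the other inner vertices with elements of $\Lambda$ so that \eqref{label} holds at $o$ and at both its children. Each of the three remaining pairs of sibling exits now has a prescribed sum in $\Lambda$. This can be met because $\Lambda=N_1\Lambda+N_2\Lambda$, and \eqref{onto} follows.

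In particular $\cL$ is not empty. It is a translate of $H^{-1}\cL_0$, where $\cL_0$ is a full lattice in $E$ which does not depend on $s$ or $H$. By \eqref{onto}, the space $E\cap\ker\pi$ has dimension $5D$, and $\cL_0$ meets it in a full lattice.

The non-empty fibers of $\pi$ in $\cB$ are Euclidean balls of dimension $5D$. Their volume is a constant multiple of
\[
F(x',z'):=\Big(\tfrac1{16}-\|(x',z')-\pi(\bar u)\|_\ell^2\Big)_+^{5D/2},
\]
where $\|\cdot\|_\ell$ is the Euclidean quotient norm induced on $\RR^{2D}$ by $\pi|_E$. Let $m(x',z')$ be the number of blocks in our collection with $\pi(u)=(x',z')$. Counting lattice points in balls, we obtain
\begin{equation}\label{count}
m(x',z')=\gamma H^{5D}\big(F(x',z')+o(1)\big)\qquad\text{on }N_{c'}\Lambda\times\Lambda ,
\end{equation}
where $\gamma>0$ does not depend on $s$ or $H$. Let $\nu$ be the number of points of $N_{c'}\Lambda\times\Lambda$ in the ellipsoid $\pi(\cB)$. Up to translation, this ellipsoid and the function $F$ depend only on $\ell$. Summing \eqref{count}, we therefore find for large $H$ that
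\begin{equation}\label{total}
n_s\geq C^{-1}\nu\gamma H^{5D}>0 .
\end{equation}

Consider a value $x'$ which occurs at $\ell$ in our collection. Let $\zeta$ be the minimizer of the quadratic function $z'\mapsto\|(x',z')-\pi(\bar u)\|^2_\ell$. Then
\[
F(x',2\zeta-z')=F(x',z')\qquad\text{for all }z'\in\RR^D .
\]
Moreover $(x',\zeta)\in\pi(\cB)$, so $\zeta\in Z$ and $2\zeta/x'\in\cC$. Choose $\theta'\in\Theta_{c'}$ within $\eta$ of $2\zeta/x'$. The map $z'\mapsto\theta'x'-z'$ is an involution of $\Lambda$. Since $F$ is Lipschitz with constant at most $C$, \eqref{count} gives
\[
|m(x',z')-m(x',\theta'x'-z')|\leq\gamma H^{5D}\big(C\eta+o(1)\big).
\]
Pair as many copies of $\ell$ of type $(c',x',z')$ as possible with copies of $\ell$ of type $(c',x',\theta'x'-z')$. These pairs fit. At a fixed point of the involution nothing is left over, because $m$ is even.

Doing this for every $x'$ leaves at most $\nu\gamma H^{5D}(C\eta+o(1))$ copies of $\ell$ unpaired. By \eqref{total}, the eight exits together leave at most $(C\eta+o(1))n_s$. This is at most $n_s/2$ for small $\eta$ and large $H$.
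\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\eta$, $H$ and the collections of Lemma~\ref{loose}, with their pairings. Let $n_s\Pi_{ss'}$ be the number of exits of type $s'$ left over in the collection for $s$. The matrix $\Pi$ is non-negative and rational, and its row sums are at most $1/2$.

Take any one block as a seed, and let $e_s$ be the number of its nine leaves which have type $s$. The row vector
\[
\omega:=e(I-\Pi)^{-1}=\sum_{k\geq0}e\,\Pi^k
\]
is rational and non-negative, and $\omega=e+\omega\Pi$. Choose a positive integer $M$ such that all the numbers $M\omega_s/n_s$ are integers.

Take $M$ copies of the seed and, for each $s$, take $M\omega_s/n_s$ copies of the collection for $s$. The total number of seed leaves and left-over exits of type $s$ is
\[
Me_s+\sum_{s'}M\omega_{s'}\Pi_{s's}=M\omega_s .
\]
This is exactly the number of entrances in the copies of the collection for $s$, and these entrances all fit $s$. We pair them off, for every $s$. Now every leaf of every block belongs to exactly one fitting pair.

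Identify the two leaves in each pair. The result is a non-empty finite loopless multigraph $\Gamma$ with degrees $2$ and $3$. The labellings define a $K$-valued function $u$ on $\Gamma$, which is positive because its values lie in $Q\cup Z$. The ratio $(A_\Gamma u)_i/u_i$ equals $\kappa$ at the vertices of degree $3$, and it lies in $\Theta_1\cup\Theta_2$ at the vertices of degree $2$. Lemma~\ref{reduce} completes the proof.
\end{proof}

\section{Consequences}\label{conseq}

In this section $\lambda$ is no longer assumed to satisfy condition (c). A conjugate below $-\lambda$ plays a part in the first proof. Such conjugates were used for equiangular lines by Schildkraut~\cite{Schildkraut}, and they also enter the multiplicity bounds of Ref.~\cite{DLY}. The new input is that above $3/\sqrt2$ no other case remains to be treated.

\begin{proof}[Proof of Corollary~\ref{lines}]
Write $\lambda=\lambda_\alpha$. The inequality $\alpha\leq1/(1+3\sqrt2)$ means that $\lambda\geq3/\sqrt2$. So the first claim follows from Theorem~\ref{main} and the theorem of Ref.~\cite{JTYZZ} quoted above.

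For the second claim, suppose that $\lambda$ is not a spectral radius. We use the following result from \cite[Theorem 2.1 and Lemma 3.1]{JTYZZ}. There is $\Delta=\Delta(\alpha)\geq2$ such that any $n$ equiangular lines in $\RR^d$ with angle $\arccos\alpha$ give a graph $G$ on $n$ vertices, with degrees at most $\Delta$, for which $\lambda I-A_G+\frac12J$ is positive semidefinite of rank at most $d$. Here $J$ is the all-ones matrix. Consequently $A_G$ has at most one eigenvalue larger than $\lambda$, counted with multiplicity, and $n\leq d+1+m$, where $m$ is the multiplicity of $\lambda$. It suffices to show that $m=O_\alpha(n^{1-c})$. We may assume that $m\geq2$ and $n\geq\Delta$.

Suppose first that $\lambda\geq3/\sqrt2$. Every conjugate of $\lambda$ is an eigenvalue of multiplicity $m$, so it is real and at most $\lambda$. By Theorem~\ref{main}, some conjugate satisfies $\lambda'<-\lambda$. For odd $k$,
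\[
0\leq\operatorname{tr}A_G^k\leq\Delta^k+n\lambda^k-m|\lambda'|^k .
\]
Taking the largest odd $k$ with $\Delta^k\leq n$ gives $m\leq2n(\lambda/|\lambda'|)^k=O_\alpha(n^{1-c})$.

Suppose now that $\lambda<3/\sqrt2$. We show that $m=O_\alpha(1)$. By interlacing, it is enough to delete $O_\alpha(1)$ vertices so that the rest has spectral radius at most $\lambda$, hence less than $\lambda$. Note that if a set of vertices spans a graph of spectral radius larger than $\lambda$, then the vertices at distance at least $2$ from it span a graph of spectral radius at most $\lambda$.

The tree made of three paths of length $R$ with a common endpoint has spectral radius tending to $3/\sqrt2$ as $R\to\infty$. Fix $R$ so that this radius exceeds $\lambda$. If $G$ contains this tree as a subgraph, we delete its vertices and their neighbors.

Otherwise, take a breadth-first spanning tree of the component of $G$ with spectral radius larger than $\lambda$. There is such a component because $m>0$. Every vertex of the spanning tree lies within distance $R$ of a longest path in it, and this path meets each level at most twice. So each level has $O_\alpha(1)$ vertices. Let $j$ be the first index such that the levels up to $j$ span a subgraph of $G$ with spectral radius larger than $\lambda$. Deleting the levels $j$ and $j+1$ finishes the proof.
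\end{proof}

\begin{proof}[Proof of Corollary~\ref{salem}]
We use Thurston's construction~\cite{Thurston} in the following form (see also Ref.~\cite{Leininger}). A connected bipartite graph with spectral radius $\lambda>2$ is the intersection graph of two multicurves filling a closed orientable surface. The product of the two positive multitwists is pseudo-Anosov, and its stretch factor $\mu$ satisfies $\mu+\mu^{-1}=\lambda^2-2$.

Given a Salem number $\mu>2$, put $\lambda:=\sqrt{2+\mu+\mu^{-1}}$. This is an algebraic integer with $\lambda^2>9/2$, and the other conjugates of $\lambda^2$ lie in $(0,4)$. Hence all conjugates of $\lambda$ lie in $[-\lambda,\lambda]$, and Theorem~\ref{main} supplies the required graph.
\end{proof}

\end{document}
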